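\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remarks} }{\end{trivlist}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{{\cal H}}
\newcommand{\NN}{{\cal N}}

\begin{document}
\title{Hyperelliptic square-tiled surfaces and the Witten genus of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We establish here a closed formula, valid in every genus, for the generating function of square-tiled surfaces in a hyperelliptic component $\HH_k$ of a stratum of abelian differentials:
\begin{equation}
N_k(q)=-\frac{1}{k^2}\Res_{a=0}\,\frac{e^{-ka/2}\,\Theta(2a)}{\Theta(a)^{k+4}}\,da
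\label{A}
\end{equation}
The notation is $\HH_{2g-1}=\HH^{hyp}(2g-2)$ and $\HH_{2g}=\HH^{hyp}(g-1,g-1)$ for $g\ge 2$. A surface with $n$ squares contributes $q^n/|\Aut|$ to $N_k$, and
$$\Theta(a)=(e^{a/2}-e^{-a/2})\prod_{j\ge 1}\frac{(1-q^je^a)(1-q^je^{-a})}{(1-q^j)^2}$$
The residue is a characteristic number. It is the Witten genus, with characteristic series $a/\Theta(a)$, of a complex quadric of dimension $k+2$, twisted by $-k/2$ times the hyperplane class. When $k=2g$ the untwisted genus also counts something, namely hyperelliptic covers of a torus with two distinct branch points:
\begin{equation}
N^\circ_g(q)=-\frac{1}{2g^2}\Res_{a=0}\,\frac{\Theta(2a)}{\Theta(a)^{2g+4}}\,da
\label{B}
\end{equation}

The problem behind these formulas is that of quasimodularity. Dijkgraaf \cite{D} and Kaneko and Zagier \cite{KaZ} found that simply branched covers of a torus are counted by quasimodular forms for $SL(2,\Z)$, and Eskin and Okounkov \cite{EO} extended this to all strata. Strata may be disconnected, and by Kontsevich and Zorich \cite{KZ} two invariants separate their components: a parity and hyperellipticity. Eskin, Okounkov and Pandharipande \cite{EOP} showed that quasimodularity persists when the parity is fixed. Their method, like that of \cite{EO}, uses characters, and it does not isolate the hyperelliptic components once $g\ge 4$. To our knowledge the question for these components has remained open. Accordingly, the volumes of components in \cite{CMSZ} depend on a separate computation for the hyperelliptic ones, due to Athreya, Eskin and Zorich \cite{AEZ}. One can pass from a hyperelliptic cover to a cover of the pillowcase, but the general theorems on those \cite{EO2,E} concern congruence subgroups. Exact counts in genus two go back to \cite{EMS,LR}.

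Our method is to sum over cylinder diagrams, as in Zorich \cite{Z}. In a hyperelliptic component the diagrams are plane trees, as Lindsey \cite{L} showed, and so their generating function satisfies a recursion. We solve this recursion exactly by a Wiener-Hopf factorization of the Weierstrass function. The closest earlier calculation that we know is that of Kazakov, Staudacher and Wynter \cite{KSW}. They used a matrix model to count, in terms of elliptic functions, a different class of quadrangulated spheres with one point of negative curvature.

Together with \cite{EO,EOP}, the two formulas complete the answer to the problem: {\it the counting function of every connected component of every stratum is a quasimodular form for $SL(2,\Z)$}. We also obtain the quasimodularity of the hyperelliptic counts with Siegel-Veech weights, which Chen, M\"oller and Zagier \cite{CMZ} proved for whole strata.

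\section{Hyperelliptic components}
We begin with the flat geometry that will be needed. For $k\ge 3$ the component $\HH_k$ consists of the pairs $(C,\omega)$ of the form
$$C:\ y^2=p(x),\qquad \omega=dx/y$$
where $p$ has degree $k+2$ and distinct roots \cite{KZ}. The zeros of $\omega$ are the points over $x=\infty$. There is one if $k$ is odd. If $k$ is even there are two, and the hyperelliptic involution $\iota$ exchanges them.

The quadratic differential $dx^2/p$ makes $S=C/\iota$ a flat sphere with a horizontal foliation. It has $k+2$ cone points of angle $\pi$, and one cone point $o$ of angle $k\pi$. There are thus $k$ horizontal rays at $o$.

The sphere determines $(C,\omega)$ up to isomorphism, because $\iota^*\omega=-\omega$. An automorphism of $S$ preserving the quadratic differential has exactly one lift preserving $\omega$, and every automorphism of $C$ commutes with $\iota$. So $\Aut(C,\omega)$ is also the automorphism group of $S$, and it acts freely on the $k$ rays. Call a surface {\it rooted} if one ray has been chosen. Then counting rooted surfaces gives $k$ times the count of surfaces with weight $1/|\Aut|$.
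\vskip .25cm
The surface is {\it square-tiled} if the integral of $\omega$ along every path beginning and ending at zeros lies in $\Z[i]$. Integration then defines a cover of the torus $\C/\Z[i]$ branched only over the origin. Its degree is the area of $C$, which is the number of squares. Every horizontal separatrix is a saddle connection of integer length. These saddle connections cut $C$ into open cylinders, each with integer circumference $w$ and integer height $h$.

Let $\Gamma\subset S$ be the image of the horizontal saddle connections. Consider one of length $\ell$. If $\iota$ moves it, its image is a {\it loop} at $o$ of length $\ell$, which uses two rays. If $\iota$ preserves it, its image is a {\it leg} of length $\ell/2$, which uses one ray and ends at a point of angle $\pi$. In both cases we call $\ell$ the {\it label}.

The graph $\Gamma$ is connected, so its faces are discs. Two cylinders exchanged by $\iota$ would produce an annular face, and therefore each cylinder is invariant. Take coordinates $(\xi,\eta)\in \R/w\Z\times(0,h)$ on a cylinder, with a zero of $\omega$ at the origin. The involution is
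$$(\xi,\eta)\mapsto(\tau-\xi,\,h-\eta)$$
and since $(\tau,h)$ is again a zero, the twist $\tau$ lies in $\Z/w\Z$. The corresponding face is the lower half of the cylinder with its top circle folded by $\xi\mapsto\tau-\xi$. A loop borders two different faces, whereas a leg is traversed twice by the boundary of one face. Hence $w$ is the sum of the labels around the face.
\vskip .25cm
Conversely, take any rooted graph of loops and legs on the oriented sphere, with $k$ rays at a single vertex $o$. Give it positive integer labels, and choose a height $h\ge 1$ and a twist $\tau\in\Z/w\Z$ for each face. The twist is measured from the first corner of the face after the root. Gluing in the folded half-cylinders gives a flat sphere with angle $k\pi$ at $o$. It has angle $\pi$ at the end of each leg and at two points of each face, which makes $k+2$ points in all.

The double cover therefore lies in $\HH_k$. It is square-tiled, because its homology relative to the zeros is generated by the horizontal saddle connections and by one segment of period $\tau+ih$ in each cylinder. The two constructions are mutually inverse, and we have:

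\begin{prp}
Rooted square-tiled surfaces in $\HH_k$ correspond bijectively to rooted plane graphs of loops and legs with $k$ rays, equipped with labels, heights and twists. The number of squares is the sum of $wh$ over the faces.
\label{bij}
\end{prp}

\begin{rmk}
\item
\noindent 1. The dual of $\Gamma$ is a plane tree with half-edges, which is the form in which these diagrams appear in \cite{L}.
\item
\noindent 2. In a general stratum the lengths of the saddle connections are subject to linear equations, which say that the two ends of each cylinder have the same length. Here the involution makes those equations automatic, so the labels are independent.
\end{rmk}

\section{The recursion}
Summing over the height and the twist of a face of perimeter $w$ gives it the weight
\begin{equation}
\psi_w=w\sum_{h\ge 1}q^{wh}=\frac{wq^w}{1-q^w}
\label{psi}
\end{equation}
Give each ray the weight $u$, and let $\NN(u)$ be the sum of the weights of all nonempty rooted labelled graphs. By Proposition \ref{bij},
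\begin{equation}
[u^k]\,\NN=kN_k\qquad (k\ge 3)
\label{root}
\end{equation}

Walk around the face containing the corner just before the root. We meet a sequence of {\it blocks}. A block is either a leg, or a loop together with everything on its other side. Let $T_\ell$ be the total weight of the blocks whose leg or outer loop has label $\ell$, and put
\begin{equation}
W(z)=1-\sum_{\ell\ge 1}T_\ell z^\ell,\qquad \frac{1}{W(z)}=\sum_{m\ge 0}b_mz^m
\label{W}
\end{equation}
Thus $b_m$ is the weight of the sequences of blocks whose labels add up to $m$.

A leg has weight $u$. On the other side of a loop with label $\ell$ is a face bounded by that loop and by a possibly empty sequence of blocks. Consequently
\begin{equation}
T_\ell=u+u^2\sum_{m\ge 0}\psi_{\ell+m}b_m
\label{rec}
\end{equation}
while the face at the root gives
\begin{equation}
\NN=\sum_{m\ge 1}\psi_mb_m
\label{N}
\end{equation}
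These sums make sense in $\C[[u,q]]$, since $\psi_w$ is divisible by $q^w$. If the $T_\ell$ are known modulo $u^j$, then (\ref{rec}) determines them modulo $u^{j+2}$. So (\ref{rec}) has exactly one solution in this ring, and it is enough to exhibit it.

\section{Factorization}
The weights $\psi_w$ are Laurent coefficients of the elliptic function
$$P(z)=\sum_{j\in\Z}\frac{q^jz}{(1-q^jz)^2}$$
Indeed, on the annulus $1<|z|<|q|^{-1}$,
\begin{equation}
P(z)=\sum_{w\ge 1}\psi_wz^w+\sum_{w\ge 1}\frac{w}{1-q^w}z^{-w}
\label{P}
\end{equation}
Up to an additive constant, $P(e^a)$ is the Weierstrass function $\wp(a)$. The classical identity $\wp'(a)=-\sigma(2a)/\sigma(a)^4$ reads
\begin{equation}
\frac{d}{da}P(e^a)=-\frac{\Theta(2a)}{\Theta(a)^4}
\label{dP}
\end{equation}

The sum in (\ref{rec}) is the coefficient of $z^\ell$ in $P(z)/W(1/z)$. We therefore look for $W$ such that $W(z)W(1/z)$ is a linear function of $P(z)$. Write $(x)_\infty=\prod_{j\ge 0}(1-q^jx)$. For $|q|<1/4$ and $t=e^a$ with $1/2<|t|<2$, define
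\begin{equation}
W(z)=\frac{(tz)_\infty\,(qz/t)_\infty}{(z)_\infty\,(qz)_\infty},\qquad
u=(t-1)\frac{(qt)_\infty\,(q/t)_\infty}{(q)_\infty^2}=e^{a/2}\,\Theta(a)
\label{sol}
\end{equation}
and define $T_\ell$ and $b_m$ by (\ref{W}). The only possible pole of $W$ in $|z|<|q|^{-1}$ is at $z=1$, and $u$ has been chosen so that $W(z)+u/(1-z)$ is holomorphic in this disc.

We claim that
\begin{equation}
W(z)W(1/z)=u^2\big(P(t)-P(z)\big)
\label{fac}
\end{equation}
With $\vartheta(x)=(x)_\infty(q/x)_\infty$, the left hand side is
\begin{equation}
\frac{\vartheta(tz)\,\vartheta(t/z)}{\vartheta(z)\,\vartheta(1/z)}
\label{theta}
\end{equation}
This is invariant under $z\mapsto qz$, because $\vartheta(qx)=-x^{-1}\vartheta(x)$. Its only pole on $\C^*/q^{\Z}$ is at $z=1$, with leading term $-u^2/(1-z)^2$. Adding $u^2P(z)$ leaves an elliptic function with at most one simple pole, hence a constant. Since (\ref{theta}) vanishes at $z=t$, the constant is $u^2P(t)$. This proves (\ref{fac}) for $q\ne0$ and $t\neq 1$, and the remaining cases follow by continuity.
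\vskip .25cm
Now divide (\ref{fac}) by $W(1/z)$ and expand on the circle $|z|=3$, where $\sum b_mz^{-m}$ converges. On this circle $-u/(1-z)$ has only negative powers of $z$. Its Taylor series at the origin, however, contributes to that of $W$, so that
$$W(z)+\frac{u}{1-z}=1+u-\sum_{\ell\ge 1}(T_\ell-u)z^\ell$$
Using (\ref{P}) we find, modulo negative powers of $z$,
$$1+u-\sum_{\ell\ge 1}(T_\ell-u)z^\ell\equiv u^2\Big(P(t)-\sum_{w\ge 1}\psi_wz^w\Big)\sum_{m\ge 0}b_mz^{-m}$$
The coefficient of $z^\ell$ is precisely the recursion (\ref{rec}). The constant term is
\begin{equation}
1+u=u^2\Big(P(t)-\sum_{m\ge 1}\psi_mb_m\Big)
\label{const}
\end{equation}

At $t=1$ we have $u=0$ and $\partial u/\partial t=1$, so $t$ is a holomorphic function of $(u,q)$ near the origin. By Cauchy's estimate for $b_m$, the sums above converge uniformly there. The Taylor series of the $T_\ell$ therefore satisfy (\ref{rec}) in $\C[[u,q]]$, and by uniqueness they are the series of Section 3. From (\ref{N}) and (\ref{const}),
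\begin{equation}
\NN=P(e^a)-\frac{1}{u^2}-\frac{1}{u}
\label{gen}
\end{equation}
So the counts in all genera are obtained at once by expanding the Weierstrass function in the coordinate $u=e^{a/2}\Theta(a)$. Integrating by parts in (\ref{root}),
\begin{equation}
kN_k=\Res_{u=0}\,u^{-k-1}P\,du=\frac1k\Res_{a=0}\,u^{-k}\,dP
\label{lag}
\end{equation}
and substituting (\ref{dP}) we obtain

\begin{thm}
For every $k\ge 3$, the generating function of square-tiled surfaces in $\HH_k$ is
$$N_k(q)=-\frac{1}{k^2}\Res_{a=0}\,\frac{e^{-ka/2}\,\Theta(2a)}{\Theta(a)^{k+4}}\,da$$
\label{one}
\end{thm}

\section{Two branch points}
In \cite{EO,EOP} different zeros lie over different points of the torus. For $\HH_{2g}$ this is a different counting problem. Fix two distinct points of $\C/\Z[i]$. Let $N_g^\circ$ be the sum of $q^{\deg}/|\Aut|$ over the covers for which the pulled-back differential lies in $\HH_{2g}$ and has one zero over each point.

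Moving the two points deforms each cover continuously within its stratum, so we may take them to be $0$ and $i/2$. We are then counting the $(C,\omega)\in\HH_{2g}$ with absolute periods in $\Z[i]$ and relative period in $i/2+\Z[i]$, together with a choice of the zero lying over $0$. Either zero may be chosen. So $N^\circ_g$ is $2/k=1/g$ times the count of rooted surfaces.

A horizontal saddle connection now has integer length and joins a zero to itself. Since $\iota$ exchanges the zeros, $\Gamma$ has no legs. As before every cylinder is invariant. Its two ends therefore contain different zeros, so its height lies in $\frac12+\Z$, while its twist is still an integer.

Conversely, take a graph without legs and with such heights and twists. Each face contains two branch points of $C\to S$, so every loop of $\Gamma$ lifts to closed curves. Hence each horizontal saddle connection joins a zero to itself, and each segment crossing a cylinder joins the two zeros. A closed path uses an even number of the latter, and a path between the two zeros an odd number. The periods are therefore as required.
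\vskip .25cm
With $r=q^{1/2}$, and writing $v$ for the weight of a ray, the equations of Section 3 become
\begin{equation}
\psi^\circ_w=\frac{wr^w}{1-q^w},\qquad T^\circ_\ell=v^2\sum_{m\ge 0}\psi^\circ_{\ell+m}b^\circ_m,\qquad \NN^\circ=\sum_{m\ge 1}\psi^\circ_mb^\circ_m
\label{rec2}
\end{equation}
They again have a unique solution in $\C[[v,r]]$. On the unit circle
$$P(rz)=\sum_{w\ge 1}\psi^\circ_w(z^w+z^{-w})$$
and this time we take
\begin{equation}
W^\circ(z)=\frac{(rtz)_\infty\,(rz/t)_\infty}{(rz)_\infty^2},\qquad v=\Theta(a)
\label{sol2}
\end{equation}
For small $r$ this has no zeros or poles in $|z|\le 2$. Replace $z$ by $rz$ in (\ref{fac}) and (\ref{theta}), and use $\vartheta(1/x)=-x^{-1}\vartheta(x)$ and $u^2=tv^2$. The result is
$$W^\circ(z)W^\circ(1/z)=\frac{\vartheta(rtz)\,\vartheta(rz/t)}{\vartheta(rz)^2}=v^2\big(P(t)-P(rz)\big)$$
Divide by $W^\circ(1/z)$ and expand on the unit circle. The positive powers of $z$ give the recursion in (\ref{rec2}), and the constant term gives
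$$\NN^\circ=P(e^a)-\frac{1}{v^2}$$
Thus $gN_g^\circ=[v^{2g}]\,\NN^\circ=\frac{1}{2g}\Res v^{-2g}\,dP$, and by (\ref{dP}) we have

\begin{thm}
For every $g\ge 2$, the generating function of torus covers in $\HH^{hyp}(g-1,g-1)$ with two distinct branch points is
$$N^\circ_g(q)=-\frac{1}{2g^2}\Res_{a=0}\,\frac{\Theta(2a)}{\Theta(a)^{2g+4}}\,da$$
\label{two}
\end{thm}

To recognize the residues, let $Q\subset \C P^{k+3}$ be a smooth quadric with hyperplane class $a$. Its tangent bundle is $(k+4){\cal O}(1)-{\cal O}-{\cal O}(2)$ in K-theory, and its class in projective space is $2a$. Its Witten genus is therefore
$$\int_{\C P^{k+3}}2a\cdot\left(\frac{a}{\Theta(a)}\right)^{k+4}\frac{\Theta(2a)}{2a}=\Res_{a=0}\,\frac{\Theta(2a)}{\Theta(a)^{k+4}}\,da$$

\section{Quasimodularity}
The ring of quasimodular forms is $\Q[G_2,G_4,G_6]$, where
$$G_{2j}=-\frac{B_{2j}}{4j}+\sum_{n\ge 1}\sigma_{2j-1}(n)q^n$$
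has weight $2j$. The ring contains all the $G_{2j}$ and is closed under $q\,d/dq$ \cite{KaZ}. We use the standard expansions
\begin{equation}
\Theta(a)=a\exp\Big(-2\sum_{j\ge 1}G_{2j}\frac{a^{2j}}{(2j)!}\Big),\qquad P(e^a)=-\frac{d^2}{da^2}\log\Theta(a)
\label{eis}
\end{equation}
Substituting the first in Theorems \ref{one} and \ref{two}, we see that $N_k$ is a quasimodular form of mixed weight at most $k+2$, and that $N^\circ_g$ is one of pure weight $2g+2$.
\vskip .25cm
Now consider any stratum $\HH(m_1,\dots,m_s)$ with $m_i\ge 1$, and fix $s$ distinct points of the torus. Take the connected covers which have a single ramification point, of index $m_i+1$, over the $i$-th point and are otherwise unramified. The {\it counting function} of a component is the sum of $q^{\deg}/|\Aut|$ over those covers which lie in it. We need three known results.

First, the sum over the whole stratum is quasimodular \cite{EO}. Secondly, if all the $m_i$ are even, so is the sum in which each cover is given the sign of the parity of its theta characteristic \cite{EOP}. Thirdly, by \cite{KZ}, the parity is constant on components, and once the hyperelliptic component (if any) is removed there remains at most one component of each parity, or at most one component if some $m_i$ is odd.

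The counting function of a hyperelliptic component is $N_{2g-1}$ or $N_g^\circ$. That of any other component is a rational linear combination of this and the sums just mentioned. Hence

\begin{thm}
The counting function of every connected component of every stratum of abelian differentials lies in $\Q[G_2,G_4,G_6]$.
\end{thm}
\vskip .25cm
The function $W$ also counts individual cylinders. A face with $j$ blocks around it has $j$ corners, on which the automorphisms preserving the face act freely. So square-tiled surfaces with a marked horizontal cylinder of circumference $w$ and height $h$, weighted by $u^kq^n/|\Aut|$, are counted by
$$wq^{wh}\sum_{j\ge 1}\frac1j[z^w]\big(1-W(z)\big)^j=-wq^{wh}\,[z^w]\log W(z)$$
By (\ref{sol}) this equals
$$q^{wh}\,\frac{t^w-1+q^w(t^{-w}-1)}{1-q^w}$$
The $p$-th Siegel-Veech weight of \cite{CMZ} is the sum of $hw^p$ over the horizontal cylinders. Multiply by $hw^p$ and sum, using $\sum hx^h=x/(1-x)^2$ and $\sum h^2x^h=x(1+x)/(1-x)^3$. The weighted count in $\HH_k$ is then the coefficient of $u^k$ in
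\begin{equation}
\sum_{h,w\ge 1}w^pq^{hw}\big(h^2(\cosh wa-1)+h\sinh wa\big)
\label{sv}
\end{equation}
The same calculation with (\ref{sol2}) shows that for two branch points it is the coefficient of $v^{2g}$ in twice the part of (\ref{sv}) which is even in $a$.

Let $p\ge -1$ be odd. Each coefficient of a power of $a$ in (\ref{sv}) is then a rational multiple of a series $\sum h^iw^jq^{hw}$ with $i,j\ge 0$ and $i+j$ odd. Up to a rational constant term this series is $(q\,d/dq)^{\min(i,j)}G_{|i-j|+1}$. By (\ref{eis}), the expansion of $a$ in powers of $u$ or of $v$ also has quasimodular coefficients. This proves

\begin{thm}
For odd $p\ge -1$, the generating functions $N_k$ and $N_g^\circ$ remain quasimodular when each surface is given its $p$-th Siegel-Veech weight.
\end{thm}

\section{Volumes and examples}
The leading asymptotics of (\ref{A}) must reproduce the Masur-Veech volumes, which gives a check in every genus. Put $q=e^{-\epsilon}$ and let $\epsilon\to0^+$. Up to exponentially small errors,
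$$G_2=\frac{\zeta(2)}{\epsilon^2}-\frac{1}{2\epsilon},\qquad G_{2j}=\frac{(2j-1)!\,\zeta(2j)}{\epsilon^{2j}}\quad(j\ge 2)$$
Set $a=\epsilon s$ and $f=\pi/\sin\pi s$. To the same accuracy, coefficient by coefficient in $s$, (\ref{eis}) gives
$$u=\epsilon f^{-1}e^{\epsilon(s+s^2)/2},\qquad dP=\epsilon^{-2}\,d(f^2)$$
Substituting in (\ref{lag}) and integrating by parts,
$$N_k\sim\frac{\epsilon^{-k-1}}{k(k+2)}\Res_{s=0}\,(1+2s)f^{k+2}\,ds$$
Taking $\sin\pi s$ as the variable, the residue is $c_k\,k!!/(k+1)!!$, where $c_k=\pi^{k+1}$ for odd $k$ and $c_k=2\pi^k$ for even $k$.

The volume, with the zeros unnumbered, is the limit of $2(k+1)n^{-k-1}$ times the number of surfaces with at most $n$ squares. By Karamata's Tauberian theorem,
$${\rm vol}\,\HH_k=\frac{2c_k}{(k+2)!}\,\frac{(k-2)!!}{(k-1)!!}$$
These are the values found in \cite{AEZ} by way of Siegel-Veech constants and Lyapunov exponents.
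\vskip .25cm
For $k=3$, the stratum $\HH(2)$, the formula gives the known series
$$N_3=\frac32G_2^2-\frac14G_4+\frac38G_2+\frac{9}{640}=3q^3+9q^4+27q^5+\dots$$
\vskip .25cm
For $k=4$, the stratum $\HH(1,1)$, we recover the series of \cite{D},
$$N_2^\circ=-\frac83G_2^3+\frac23G_2G_4+\frac{7}{180}G_6$$
and for square-tiled surfaces
$$N_4=\frac12N_2^\circ-2G_2^2+\frac16G_4-\frac13G_2-\frac{1}{90}=7q^4+\dots$$
\vskip .25cm
For $k=5$, the component $\HH^{hyp}(4)$,
\begin{eqnarray*}
N_5&=&\frac{25}{6}G_2^3-\frac{7}{12}G_2G_4-\frac{11}{360}G_6+\frac{125}{48}G_2^2-\frac{35}{288}G_4+\frac{125}{384}G_2+\frac{625}{64512}\\
&=&18q^5+70q^6+\dots
\end{eqnarray*}
In genus three the parity still distinguishes the hyperelliptic component, so quasimodularity there also follows from \cite{EOP}. From $k=7$ onwards it does not.

\end{document}
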